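\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sg}{sgn}

\begin{document}

\title{Cancellation Beyond the Exponent $3/4$\\ and the Regularity of\\ Automorphic Distributions for $GL(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The regularity of an automorphic distribution is governed by the sums $\sum_{n\le N}a_ne(n\alpha)$ formed from the coefficients of the corresponding $L$-function. The cancellation conjecture predicts that these sums are $O(N^{1/2+\e})$, uniformly in $\alpha$. For cusp forms on $GL(3,\Z)\backslash GL(3,\R)$, the best known exponent has been the $3/4$ obtained by Miller in 2004. We lower it, unconditionally, to $3/4-1/1540$. As consequences we improve the H\"older regularity of automorphic distributions for $GL(3)$, and obtain cancellation in sums of the $a_n$ against Kloosterman sums over ranges shorter than the modulus. The proof uses Hecke operators to replace one frequency by many, and a large sieve inequality to show that these cannot all be large at once.
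\end{abstract}

\section{Introduction}\label{intro}

Wilton showed in 1929 that the coefficients of Ramanujan's cusp form cancel against every additive character, almost as strongly as Parseval's identity permits \cite{Wi}. In the unitary normalization, and with $e(x)=e^{2\pi ix}$,
\begin{equation}\label{conj}
\sum_{n\le N}a_n\,e(n\alpha)\ =\ O(N^{1/2+\e})\,,\qquad\text{uniformly in }\alpha\in\R\,.
\end{equation}
The same holds for all cusp forms on $GL(2)$. Miller and Schmid \cite[\S3]{MS1} explain this as a regularity theorem: (\ref{conj}) is equivalent to the H\"older continuity, of every index below $1/2$, of the highly oscillatory function $\sum n^{-1}a_ne(nx)$. They also record the \emph{cancellation conjecture}, according to which (\ref{conj}) persists for cusp forms on $GL(n)$.

The first open case is $GL(3)$. Miller \cite{Mi} proved the bound $O(N^{3/4+\e})$ there, by combining the Voronoi summation formula of \cite{MS2} with Weil's estimate for Kloosterman sums. His theorem has since been made uniform in the cusp form \cite{LY,Li} and extended to number fields \cite{Qi}, always with the same exponent, and it remains a standard tool; see \cite[Theorem 2.1]{GM} for a current example. To our knowledge the exponent has never been lowered. We prove that
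\begin{equation}\label{new}
\sum_{n\le N}a_n\,e(n\alpha)\ =\ O\bigl(N^{\frac34-\frac1{1540}+\e}\bigr)\,,\qquad\text{uniformly in }\alpha\in\R\,,
\end{equation}
for every cusp form on $GL(3,\Z)\backslash GL(3,\R)$. Neither self-duality nor the Ramanujan conjecture is assumed.

The difficulty is visible when $\alpha=u/c$ with $c$ close to $\sqrt N$. Voronoi summation then turns the sum into one of the shape
\begin{equation}\label{dual}
\sum_{m\le c}\ \overline{a_m}\ S(\bar u,m;c)\,,
\end{equation}
and Weil's estimate gives $c^{3/2}=N^{3/4}$. As Miller points out, any improvement must detect cancellation in such sums. But their length is only the cube root of the conductor $c^3$. For comparison, the general theorem of Kowalski, Lin, Michel and Sawin \cite{KLMS} on twists by functions of prime period $c$ requires a length greater than $c^{4/3}$.

We do not estimate (\ref{dual}) directly. The Hecke relation at a prime $p$ expresses a sum of length $N$ and frequency $\alpha$ through the average of the $p$ sums of length $Np$ and frequencies $(\alpha+b)/p$. As $p$ ranges over the primes of size $P$, we obtain about $P^2$ sums of length $X=NP$. Taken singly, each is worse off than the original. However, Voronoi summation presents all of them as inner products of \emph{one} vector $(\overline{a_m})_{m\le\sqrt X}$ with various vectors of Kloosterman sums. If those vectors are nearly orthogonal, Bessel's inequality bounds the average of the $P^2$ sums by
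\[
X^{3/4}P^{-1}\ =\ N^{3/4}P^{-1/4}\,.
\]
The loss caused by lengthening the sum is thus more than recovered. It remains to prove the orthogonality. This leads to incomplete Kloosterman sums whose length is exactly the square root of the modulus, where completion saves nothing. The modulus is a product of two numbers, each about as large as the length, and we have no control over their factorization. We remove one of the two from the problem by a fourth moment argument.

Several of the ingredients have a history. Amplification by Hecke eigenvalues goes back to Duke, Friedlander and Iwaniec \cite{DFI}; it was applied to periods by Venkatesh \cite{Ve}, and to twists on $GL(3)$ in \cite{HN,KLMS}. Sums of square root length have been treated by the $q$-analogue of van der Corput's method when the modulus has a factor of convenient size: see Heath-Brown \cite{HB} and Irving \cite{Ir}, and Blomer and Mili\'cevi\'c \cite{BM} for products of Kloosterman sums. A saving for balanced composite moduli is also announced in \cite[Theorem 10.6]{Pre}. We prove the auxiliary estimate that we need from the beginning, and claim no priority for it.

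The paper is arranged as follows. Section \ref{autosec} collects the facts about $GL(3)$ that we quote. Section \ref{regsec} states the main theorem and derives its consequences. In section \ref{ratsec} we bound the sums near a rational point by a mean square of dual sums. Section \ref{kloosec} contains the estimate for short Kloosterman sums and the resulting large sieve inequality; it involves no automorphic forms. The proof is completed in section \ref{ampsec}, and the last section discusses the size of the saving.

\section{Automorphic distributions}\label{autosec}

We fix a cuspidal $GL(3,\Z)$-automorphic representation of $GL(3,\R)$, of any archimedean type. As in \cite{MS2}, it has parameters $\lambda_j\in\C$ and $\delta_j\in\Z/2\Z$, $1\le j\le3$, with $\sum\lambda_j=0$, and Fourier coefficients $a_{m,n}$, which depend only on $|m|$ and $|n|$. Up to constant factors, the abelian Fourier components of its automorphic distribution are
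\begin{equation}\label{tau}
\tau_q(x)\ =\ \sum_{n\ne0}a_{n,q}\,(\sg n)^{\delta_1}|n|^{-\lambda_1}e(nx)\,,\qquad q\ge1\,.
\end{equation}
Cusp forms are finite linear combinations of Hecke eigenforms, so we lose nothing by assuming that we have an eigenform, with $a_{1,1}=1$. We write $a_n=a_{1,n}$, and set $a_x=0$ if $x$ is not an integer. Then $a_{n,m}=\overline{a_{m,n}}$, and for $p$ prime and $n,q\ge1$,
\begin{equation}\label{hecke}
a_pa_n\,=\,a_{pn}+\overline{a_p}\,a_{n/p}-a_{n/p^2}\,,\qquad
a_{q,n}\,=\sum_{d\mid(q,n)}\mu(d)\,a_{q/d,1}\,a_{n/d}\,.
\end{equation}

Throughout, $\e$ is an arbitrarily small positive number, which may change from one occurrence to the next. Implied constants may depend on $\e$, on the cusp form and on fixed test functions, but never on a frequency. A bar over a residue class denotes its inverse, and
\[
S(u,m;c)\ =\ \sum_{x\in(\Z/c\Z)^*}e\Bigl(\frac{u\bar x+mx}c\Bigr)\,.
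\]
This sum is real. By Weil's estimate it is $O(c^{1/2+\e})$ when $(u,c)=1$.

We need two statements about the average size of the coefficients. Rankin--Selberg theory gives, for $T\ge1$,
\begin{equation}\label{RS}
\sum_{md^2\le T}|a_{m,d}|^2\ \ll\ T\,,\qquad\text{hence}\qquad\sum_{md^2\le T}\frac{|a_{m,d}|^2}{md^2}\ \ll\ \log 2T\,;
\end{equation}
see \cite[\S1]{Mi}. The prime number theorem for the Rankin--Selberg $L$-function, $\sum_{p\le x}|a_p|^2\log p\sim x$, is unconditional for $GL(3)$ \cite{LWY,WY}. Thus, for large $P$,
\begin{equation}\label{PNT}
\sum_{P<p\le2P}|a_p|^2\ \asymp\ \frac P{\log P}\,.
\end{equation}

Let $\widetilde f(s)=\int_0^\infty f(x)x^{s-1}dx$ denote the Mellin transform.

\begin{thm}[{\cite[Theorem 1.18]{MS2}}]\label{voronoi}
For $f\in C_c^\infty(0,\infty)$, $c\ge1$ and $(u,c)=1$,
\[
\sum_{n\ge1}a_n\,e\Bigl(\frac{nu}c\Bigr)f(n)\ =\ \sum_{d\mid c}\frac cd\sum_{m\ne0}\frac{a_{m,d}}{|m|}\,S(-\bar u,m;c/d)\,F\Bigl(\frac{md^2}{c^3}\Bigr),
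\]
where, for $x>0$ and any $\sigma\ge-\frac12$,
\[
F(\pm x)\ =\ \frac1{2\pi i}\int_{\Re s=\sigma}K_\pm(s)\,\widetilde f(-s)\,x^{-s}\,ds\,.
\]
The functions $K_\pm$ depend only on the $\lambda_j$ and $\delta_j$. They are holomorphic for $\Re s\ge-\frac12$, and there satisfy $K_\pm(\sigma+it)\ll_\sigma(1+|t|)^{3\sigma+3/2}$.
\end{thm}

The $K_\pm$ are linear combinations of two quotients of Gamma factors. Their holomorphy in the stated region is checked in \cite[\S2]{Mi}, and the bound is Stirling's formula.

\section{Regularity properties}\label{regsec}

From now on,
\begin{equation}\label{theta}
\theta\ =\ \frac34-\frac1{1540}\,.
\end{equation}

\begin{thm}\label{main}
For every $q\ge1$ and $\e>0$,
\[
\sum_{n\le N}a_{q,n}\,e(n\alpha)\ \ll_{q,\e}\ N^{\theta+\e}\,,
\]
uniformly in $N\ge1$ and $\alpha\in\R$.
\end{thm}

The proof occupies sections \ref{ratsec}--\ref{ampsec}. We first draw two consequences.

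As in \cite[\S3]{MS1}, the H\"older classes $C^\beta(\R)$ are extended to all real $\beta$ by differentiation, and $C^{<\beta}(\R)$ is the intersection of the classes of index less than $\beta$.

\begin{cor}\label{holder}
The distributions {\rm(\ref{tau})} belong to $C^{<\Re\lambda_1-\theta}(\R)$. The function $\sum_{n\ge1}n^{-1}a_ne(nx)$ is H\"older continuous of every index less than $\frac14+\frac1{1540}$.
\end{cor}

\begin{proof}
We use the following criterion from \cite[\S3]{MS1}. If $\beta\le1$, and if $\sum_{n\le N}nc_ne(nx)\ll N^{1-\beta+\e}$ uniformly in $x$, then $\sum_{n\ge1}n^{-s}c_ne(nx)$ lies in $C^{<\beta+\Re s}(\R)$ for every $s\in\C$. By theorem \ref{main} and partial summation, the hypothesis holds with $\beta=-\theta$ for $c_n=a_{q,n}$, and hence also for $c_n=a_{n,q}=\overline{a_{q,n}}$.
\end{proof}

The previously known indices were $\Re\lambda_1-\frac34$ and $\frac14$ \cite{Mi}. Next we return to the sums (\ref{dual}).

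\begin{cor}\label{kltwist}
Let $W\in C_c^\infty(0,\infty)$ be fixed. If $q$ is prime, $(k,q)=1$ and $1\le M\le q^3$, then
\[
\sum_{m\ge1}a_m\,\frac{S(k,m;q)}{\sqrt q}\,W\Bigl(\frac mM\Bigr)\ \ll\ q^{3\theta-\frac32+\e}M^{1-\theta}\,.
\]
In particular, the sum is $O(q^{1-1/770+\e})$ for $M=q$. There is a power saving over the trivial bound $O(M)$ as soon as $M\ge q^{576/577+\e}$.
\end{cor}

\begin{proof}
Open the Kloosterman sum and apply theorem \ref{voronoi} with $c=q$. The transform of $W(x/M)$ is $F_0(Mx)$, where both $F_0(x)$ and $xF_0'(x)$ are $O(\min(|x|^{1/2},|x|^{-2}))$. Since
\[
\sum_{x\in(\Z/q\Z)^*}e\Bigl(\frac{k\bar x}q\Bigr)S(-\bar x,n;q)\ =\ q\,e\Bigl(\frac{n\bar k}q\Bigr)-\sum_{y=1}^{q-1}e\Bigl(\frac{ny}q\Bigr),
\]
the contribution of $d=1$ to $\sum a_mS(k,m;q)W(m/M)$ is at most
\[
2q^2\ \sup_{\beta\in\R}\ \Bigl|\sum_{n\ne0}\frac{a_{n,1}}{|n|}\,e(n\beta)\,F_0\Bigl(\frac{nM}{q^3}\Bigr)\Bigr|\ \ll\ q^2\Bigl(\frac{q^3}M\Bigr)^{\theta-1+\e}.
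\]
Here we used theorem \ref{main}, partial summation, and $\theta>\frac12$. The contribution of $d=q$ is $-\sum_{n\ne0}|n|^{-1}a_{n,q}F_0(nM/q)$. By (\ref{RS}), the sum of $|a_{n,q}|/n$ over a dyadic range is $O(q)$, so this contribution is $O(q)$. It is dominated by the first.
\end{proof}

With $3/4$ in place of $\theta$, the same argument gives a saving only for $M>q$.

\section{Behavior near rational points}\label{ratsec}

Fix a smooth function $g$, supported in $[\frac12,2]$, with $\sum_{\nu\ge0}g(x/2^\nu)=1$ for $x\ge1$. We shall work with the smoothed sums
\begin{equation}\label{Sigma}
\Sigma(\beta,X)\ =\ \sum_{n\ge1}a_n\,e(n\beta)\,g(n/X)\,.
\end{equation}
For $(u,c)=1$, $d\mid c$, $t\in\R$ and $M\ge1$, put
\begin{equation}\label{D}
D_d^\pm(u/c,t)\ =\ \frac1{\sqrt c}\sum_{1\le m\le M/d^2}\frac{a_{m,d}}{m^{1/2+it}}\,S(\pm\bar u,m;c/d)\,.
\end{equation}
The fraction $u/c$ enters (\ref{D}) essentially through the Kloosterman sums alone. The next lemma removes all other dependence on the frequency.

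\begin{lem}\label{meansquare}
Fix $\e>0$, and let $X$ be large. Suppose $(u,c)=1$,
\[
Y\ \ge\ 1+X\,|\beta-u/c|\,,\qquad cY\ \le\ 10\sqrt X\,.
\]
If $X^\e cY\le M\le X$ and $T\ge X^\e Y$, then
\[
|\Sigma(\beta,X)|^2\ \ll\ 1\,+\,X^{1+\e}\sum_\pm\sum_{d\mid c}\int_{-T}^T|D_d^\pm(u/c,t)|^2\,dt\,.
\]
\end{lem}

\begin{proof}
Let $\xi=X(\beta-u/c)$ and $h(x)=g(x)e(\xi x)$. We apply theorem \ref{voronoi} to $f(x)=h(x/X)$, for which $\widetilde f(-s)=X^{-s}\widetilde h(-s)$. Integration by parts and Plancherel's theorem show that
\begin{equation}\label{hbounds}
\widetilde h(\sigma+it)\ \ll_{\sigma,j}\ \Bigl(1+\frac{|t|}Y\Bigr)^{-j}\quad(j\ge0)\,,\qquad\int_\R|\widetilde h(\tfrac12+it)|^2\,dt\ \ll\ 1\,.
\end{equation}
Since $(cY)^2\le100X$, we have for every $\sigma>0$
\[
F\Bigl(\pm\frac{md^2}{c^3}\Bigr)\ \ll_\sigma\ Y^{5/2}\Bigl(\frac{(cY)^3}{Xmd^2}\Bigr)^{\sigma}\ \ll_\sigma\ Y^{5/2}\Bigl(\frac{cY}{md^2}\Bigr)^{\sigma}.
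\]
Taking $\sigma$ large, and using (\ref{RS}), we see that the terms with $|m|d^2>M$ contribute $O(1)$.

In the other terms we take $\sigma=-\frac12$, where $K_\pm$ is bounded. By (\ref{hbounds}), the part of the integral with $|t|>T$ also contributes $O(1)$. Now
\[
\frac c{d\,m}\Bigl(\frac{Xmd^2}{c^3}\Bigr)^{1/2}=\ \Bigl(\frac X{cm}\Bigr)^{1/2},\qquad S(-\bar u,-m;c/d)=S(\bar u,m;c/d)\,,
\]
and consequently
\[
|\Sigma(\beta,X)|\ \ll\ 1+X^{1/2}\sum_\pm\sum_{d\mid c}\int_{-T}^T|\widetilde h(\tfrac12-it)|\,|D_d^\pm(u/c,t)|\,dt\,.
\]
The lemma follows from Cauchy's inequality, (\ref{hbounds}), and the divisor bound.
\end{proof}

\begin{cor}\label{major}
If $X\ge1$, $(u,c)=1$ and $H=c+X|c\beta-u|\le2\sqrt X$, then $\Sigma(\beta,X)\ll X^{1/2+\e}H^{1/2}$. In particular, for all $\beta\in\R$,
\begin{equation}\label{miller}
\Sigma(\beta,X)\ \ll\ X^{3/4+\e}\,.
\end{equation}
\end{cor}

\begin{proof}
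We may suppose $X$ is large. Take $Y=H/c$, $M=X^\e H$ and $T=X^\e Y$. Weil's estimate and the mean value theorem for Dirichlet polynomials \cite[Theorem 9.1]{IK} give
\[
\int_{-T}^T|D_d^\pm(u/c,t)|^2dt\ \ll\ \frac{X^\e}d\Bigl(T+\frac M{d^2}\Bigr)\sum_{m\le M/d^2}\frac{|a_{m,d}|^2}m\ \ll\ X^\e H\sum_{m\le M/d^2}\frac{|a_{m,d}|^2}{md^2}\,,
\]
because $dY\le H$. Now sum over $d$, using (\ref{RS}). For the last assertion, Dirichlet's approximation theorem provides a reduced fraction $u/c$ with $c\le\sqrt X$ and $|c\beta-u|\le X^{-1/2}$.
\end{proof}

The bound (\ref{miller}) is Miller's theorem in smoothed form. We shall use it for error terms.

\section{Short Kloosterman sums}\label{kloosec}

We cannot choose our moduli to be squarefree, so we begin with a complete sum estimate valid for all moduli.

\begin{lem}\label{complete}
Let $r\ge1$, and let $b,\kappa_1,\dots,\kappa_4,h_1,\dots,h_4$ be integers, with $h_1=0$ and $(\kappa_1,r)=1$. Then
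\[
\sum_{y}\ e\Bigl(\frac1r\Bigl(by+\sum_{i=1}^4\kappa_i\,\overline{y+h_i}\Bigr)\Bigr)\ \ll\ r^{5/6+\e}\,(h_2,r)(h_3,r)(h_4,r)\,,
\]
where $y$ runs over the classes modulo $r$ for which every $y+h_i$ is invertible.
\end{lem}

\begin{proof}
By the Chinese remainder theorem, it suffices to prove this for a prime power $r=\ell^n$, with $\e=0$ and an absolute constant. Let $v$ be the $\ell$-adic valuation, extended to $\overline\Q_\ell$, and let $t=v(h_2h_3h_4)$. The bound is trivial unless $6t<n$, which we assume. If $n=1$, then $t=0$, and
\[
\phi(y)\ =\ by+\sum_{i=1}^4\frac{\kappa_i}{y+h_i}
\]
has a simple pole at $0$ modulo $\ell$. Weil's estimate for rational functions \cite{MM} then bounds the sum by $O(\ell^{1/2})$.

Suppose $n\ge2$, and put $t'=t+v(120)$. If $n\le t'+1$, then $\ell\le5$ and $n\le4$, so there is nothing to prove. Otherwise we set
\begin{equation}\label{mu}
\mu\ =\ \Bigl\lfloor\frac{n-t'-2}5\Bigr\rfloor\ \ge\ 0\,,\qquad\text{and note that}\qquad\mu+1\ \ge\ \frac{n-t'}6\,.
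\end{equation}
Call $y\in\Z_\ell$ admissible if all $x_i=(y+h_i)^{-1}$ are units. For such $y$, and $z\in\ell\Z_\ell$,
\[
\phi'(y+z)=\sum_{\nu\ge0}\phi_\nu z^\nu,\qquad\phi_\nu=(-1)^{\nu+1}(\nu+1)\sum_{i=1}^4\kappa_ix_i^{\nu+2}\quad(\nu\ge1)\,.
\]
The quantity
\[
\sum_{i=1}^4\kappa_ix_i^3\prod_{j=2}^4(x_i-x_j)\ =\ \kappa_1x_1^3\prod_{j=2}^4(x_1-x_j)
\]
has valuation $t$. It is a $\Z_\ell$-linear combination of the four sums $\sum_i\kappa_ix_i^{\nu+2}$, $1\le\nu\le4$. Therefore
\begin{equation}\label{vander}
\min_{1\le\nu\le4}v(\phi_\nu)\ \le\ t+v(60)\,.
\end{equation}

Write $\phi'(y)=R(y)\prod_i(y+h_i)^{-2}$, where $R$ is a non-zero polynomial of degree at most $8$. Call $y$ exceptional if $v(y-\zeta)>\mu$ for some root $\zeta\in\overline\Q_\ell$ of $R$. The exceptional $y$ form at most $8$ classes modulo $\ell^{\mu+1}$. By (\ref{mu}), they contribute at most $8\ell^{n-\mu-1}\ll\ell^{5n/6+t}$.

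We claim that every other admissible class modulo $\ell^{\mu+1}$ contributes zero. The valuation $w=v(\phi'(y))$ is constant on such a class. The identity
\[
\frac{\phi'(y+z)}{\phi'(y)}\ =\ \prod_\zeta\Bigl(1+\frac z{y-\zeta}\Bigr)\prod_i(1+x_iz)^{-2}
\]
shows that $v(\phi_\nu)\ge w-\mu\nu$ for all $\nu$. Hence $w\le t+v(60)+4\mu$, by (\ref{vander}). It follows that $k=n-1-w$ satisfies $k\ge\mu+1+v(2)$. For $x\in\Z$,
\[
\phi(y+\ell^kx)-\phi(y)\ =\ \sum_{\nu\ge0}\frac{\phi_\nu\,(\ell^kx)^{\nu+1}}{\nu+1}\,,
\]
and each term with $\nu\ge1$ has valuation at least
\[
n-1+\nu(k-\mu)-v(\nu+1)\ \ge\ n\,.
\]
The term with $\nu=0$ is $\ell^{n-1}x$ times a unit. Translation by $\ell^kx$ preserves the class, so averaging over $0\le x<\ell$ proves the claim.
\end{proof}

For the remainder of the paper, $\eta=1/96$.

\begin{prop}\label{short}
Let $r\le s$ be coprime positive integers, and let $A,B\in\Z$, with $(A,r)=1$. For any set $I$ of at most $s$ consecutive integers,
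\[
\sum_{k\in I,\ (k,rs)=1}e\Bigl(\frac{A\bar k}r+\frac{B\bar k}s\Bigr)\ \ll\ s^{1+\e}\,r^{-\eta}\,.
\]
\end{prop}

\begin{proof}
Denote the sum by $E$. We may suppose that $s$ is large and $r\ge s^\e$. Let $J=r^{1/24}$, and let $\mathcal J$ be the set of primes in $(J,2J]$ which do not divide $rs$. Then $|\mathcal J|\gg J/\log J$.

Define a function $\Phi$ on $\Z/s\Z$ as follows. If $x$ is the class of an element $k\in I$ coprime to $r$, then $\Phi(x)=e(A\bar k/r)$. Otherwise $\Phi(x)=0$. For every $j\in\mathcal J$,
\[
E\ =\sum_{x\in(\Z/s\Z)^*}\Phi(x)\,e\Bigl(\frac{B\bar x}s\Bigr)\ =\sum_{z\in(\Z/s\Z)^*}\Phi(\bar jz)\,e\Bigl(j\,\frac{B\bar z}s\Bigr).
\]
The second factor on the right is a \emph{linear} phase in $j$. Summing over $j$, we find
\[
|\mathcal J|\,|E|\ \le\sum_{z\in\Z/s\Z}\max_{\vartheta\in\R}|\Psi_z(\vartheta)|\,,\qquad\Psi_z(\vartheta)=\sum_{j\in\mathcal J}\Phi(\bar jz)\,e(j\vartheta)\,.
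\]
The trigonometric polynomial $\Psi_z^2$ has $O(J)$ terms. Thus $\max|\Psi_z|^4\ll J\int_0^1|\Psi_z|^4$, and by H\"older's inequality,
\begin{equation}\label{fourth}
|\mathcal J|^4|E|^4\ \ll\ s^3J\sum_{\substack{j_1,\dots,j_4\in\mathcal J\\ j_1+j_2=j_3+j_4}}|Z(j_1,\dots,j_4)|\,,
\end{equation}
where
\[
Z(j_1,\dots,j_4)\ =\sum_{z\in\Z/s\Z}\Phi(\bar j_1z)\,\Phi(\bar j_2z)\,\overline{\Phi(\bar j_3z)\,\Phi(\bar j_4z)}\,.
\]
There are $O(J^2)$ quadruples in (\ref{fourth}) with a repeated entry, and for them we use $|Z|\le s$. For the $O(J^3)$ others we shall prove
\begin{equation}\label{Zbound}
Z(j_1,\dots,j_4)\ \ll\ s^{1+\e}J^{-1}\,.
\end{equation}
This gives $|E|^4\ll s^{4+\e}J^{-1}$, which is the proposition.

By definition, $Z$ is the sum of $e\bigl(A(\bar k_1+\bar k_2-\bar k_3-\bar k_4)/r\bigr)$ over all $k_1,\dots,k_4\in I$ which are coprime to $r$ and satisfy $j_1k_1\equiv\dots\equiv j_4k_4\pmod s$. Write
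\begin{equation}\label{lines}
j_ik_i\ =\ j_1k_1+s\,h_i\qquad(1\le i\le4)\,,
\end{equation}
so that $h_1=0$. Each of $h_2,h_3,h_4$ is confined to an interval of length $O(J)$.

Fix these three integers. Since the $j_i$ are distinct primes, the integrality of the $k_i$ in (\ref{lines}) restricts $k_1$ to one class modulo $j_2j_3j_4$. The conditions $k_i\in I$ restrict $k_1$ to a subinterval of $I$. Hence $k_1=k_0+j_2j_3j_4\,x$, where $x$ runs over an interval of $O(s/J^3)$ integers. Put $y\equiv\bar sj_1k_1\pmod r$. This is an affine function of $x$ with invertible slope, and
\[
\bar k_i\ \equiv\ \bar s\,j_i\,\overline{y+h_i}\pmod r\,.
\]
We complete the sum over $x$ modulo $r$, and apply lemma \ref{complete} with $\kappa_i=\pm A\bar sj_i$. As $s\ge r$, the contribution of $(h_2,h_3,h_4)$ to $Z$ is
\begin{equation}\label{oneline}
\ll\ \Bigl(\frac s{J^3r}+\log r\Bigr)r^{5/6+\e}\prod_{i=2}^4(h_i,r)\ \ll\ s^{1+\e}r^{-1/6}\prod_{i=2}^4(h_i,r)\,.
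\end{equation}

Now consider an interval of length $O(J)$, and sort its elements $h$ according to the divisor $(h,r)$ of $r$. Only $O(r^\e)$ of them have $(h,r)>J$, and the sum of $(h,r)$ over the others is $O(Jr^\e)$. For the $O(J^2r^\e)$ triples in which some $(h_i,r)$ exceeds $J$, we use the trivial bound $O(s/J^3)$. For the rest we use (\ref{oneline}). Altogether,
\[
Z\ \ll\ s^{1+\e}\bigl(J^{-1}+J^3r^{-1/6}\bigr)\,,
\]
and this is (\ref{Zbound}).
\end{proof}

We can now prove that vectors of Kloosterman sums with different moduli are nearly orthogonal, even when their length does not exceed the moduli by more than a constant factor.

\begin{prop}\label{sieve}
Let $Q\ge1$ and $L\ge2Q$. Let $\mathcal C$ be a set of integers in $(Q,2Q]$, and for each $c\in\mathcal C$ let $\mathcal U_c$ be a set of at most $U$ invertible classes modulo $c$. Put
\[
G\ =\ \max_{c\in\mathcal C}\ \sum_{c'\in\mathcal C,\ c'\ne c}(c,c')\Bigl(\frac{(c,c')}Q\Bigr)^\eta.
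\]
Then, for any complex numbers $\xi_m$,
\[
\sum_{c\in\mathcal C}\sum_{u\in\mathcal U_c}\frac1c\,\Bigl|\sum_{1\le m\le L}\xi_m\,S(u,m;c)\Bigr|^2\ \ll\ L^{1+\e}\,(1+UG)\sum_{1\le m\le L}|\xi_m|^2\,.
\]
\end{prop}

\begin{proof}
Choose a Schwartz function $w\ge0$, with $w\ge1$ on $[0,1]$, whose Fourier transform $\widehat w$ is supported in $[-1,1]$. By duality, it suffices to show that
\begin{equation}\label{dualform}
\sum_{m\in\Z}w\Bigl(\frac mL\Bigr)\Bigl|\sum_{c,u}\frac{z_{c,u}}{\sqrt c}\,S(u,m;c)\Bigr|^2\ \ll\ L^{1+\e}(1+UG)\sum_{c,u}|z_{c,u}|^2
\end{equation}
for all complex $z_{c,u}$. Expand the square into pairs of moduli $c,c'$.

Consider first $c=c'$. The sum of $w(m/L)$ over a class modulo $c$ is $O(L/c)$, and two applications of Parseval's identity give
\[
\sum_{m\in\Z/c\Z}\Bigl|\sum_uz_{c,u}S(u,m;c)\Bigr|^2\ \le\ c^2\sum_u|z_{c,u}|^2\,.
\]
These terms therefore contribute $O(L\sum|z_{c,u}|^2)$.

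For $c\ne c'$, write $f=(c,c')$. We claim that
\begin{equation}\label{correlation}
\sum_{m\in\Z}w\Bigl(\frac mL\Bigr)S(u,m;c)\,S(u',m;c')\ \ll\ L^{1+\e}\,Q\,f\,\Bigl(\frac fQ\Bigr)^\eta.
\end{equation}
Together with $2|z_{c,u}z_{c',u'}|\le|z_{c,u}|^2+|z_{c',u'}|^2$, this implies (\ref{dualform}).

Let $r$ be the part of $c$ composed of the primes which divide $c$ to a higher power than they divide $c'$. Let $s$ be the part of $c'$ composed of all other primes. Then
\[
c=rf_1\,,\qquad c'=sf_2\,,\qquad f_1f_2=f\,,\qquad(r,s)=(r,f_1)=(s,f_2)=1\,.
\]
By twisted multiplicativity, $S(u,m;c)=S(u_1,m;r)\,S(u\bar r^2,m;f_1)$ with $(u_1,r)=1$. Likewise $S(u',m;c')$ has a factor $S(u_2,m;s)$ with $(u_2,s)=1$. Opening the two sums of moduli $f_1$ and $f_2$, we bound the left side of (\ref{correlation}) by the absolute values of at most $f$ sums of the form
\begin{multline*}
\sum_{m\in\Z}w\Bigl(\frac mL\Bigr)e(m\vartheta)\,S(u_1,m;r)\,S(u_2,m;s)\\
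=\ L\sum_{(k,rs)=1}\widehat w\Bigl(-L\Bigl(\frac k{rs}+\vartheta\Bigr)\Bigr)\,e\Bigl(\frac{u_1s\,\bar k}r+\frac{u_2r\,\bar k}s\Bigr),
\end{multline*}
with $\vartheta\in\R$. The equality is Poisson summation. On the right, $k$ is restricted to an interval of length $2rs/L\le2\min(r,s)$, and the weight has bounded variation. Both numerators are invertible, so we can apply proposition \ref{short} with the smaller of $r,s$ as first modulus. After partial summation, the last display is
\[
\ll\ L\,\max(r,s)^{1+\e}\min(r,s)^{-\eta}\,.
\]
Since $Q/f\le r,s\le2Q$, this proves (\ref{correlation}).
\end{proof}

\section{Behavior at arbitrary points}\label{ampsec}

We shall prove that
\begin{equation}\label{goal}
\Sigma(\alpha,N)\ \ll\ N^{\theta+\e}\,,\qquad\text{uniformly in }\alpha\,.
\end{equation}
This implies theorem \ref{main}. Indeed, for $N\ge1$, the sum of the $\Sigma(\alpha,2^\nu)$ over $1\le2^\nu\le2N$ is a trigonometric polynomial of size $O(N^{\theta+\e})$, whose $n$-th coefficient equals $a_n$ for $1\le n\le N$. Convolving it with $\sum_{1\le n\le N}e(n\alpha)$, whose $L^1$ norm is $O(\log2N)$, gives the theorem for $q=1$. The second identity in (\ref{hecke}) then gives it for all $q$.

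Let $N$ be large, and put
\begin{equation}\label{params}
P=N^{1/385},\qquad X=NP\,,\qquad C=\sqrt X\,.
\end{equation}
These choices ensure that
\begin{equation}\label{balance}
P^2\,(P/C)^\eta\ =\ 1\,,\qquad X^{3/4}P^{-1}\ =\ N^{3/4}P^{-1/4}\ =\ N^\theta\,.
\end{equation}
In this section $p$ runs over the primes in $(P,2P]$, and $b$ over the integers $0\le b<p$. Set $\beta_{p,b}=(\alpha+b)/p$. The first identity in (\ref{hecke}) and the orthogonality of additive characters give
\begin{equation}\label{lift}
a_p\,\Sigma(\alpha,N)\ =\ \frac1p\sum_b\Sigma(\beta_{p,b},Np)\ +\ \overline{a_p}\,\Sigma(p\alpha,N/p)\ -\ \Sigma(p^2\alpha,N/p^2)\,.
\end{equation}
We multiply by $\overline{a_p}$ and sum over $p$. By (\ref{PNT}), both $\sum|a_p|^2$ and $\sum|a_p|$ are $O(P)$, and the former is $\gg P/\log P$. Estimating the last two terms of (\ref{lift}) by (\ref{miller}), we obtain
\[
|\Sigma(\alpha,N)|\ \ll\ \frac{\log P}{P^2}\sum_{p,b}|a_p|\,|\Sigma(\beta_{p,b},Np)|\ +\ N^\e(N/P)^{3/4}\,.
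\]
In view of (\ref{balance}), it is enough to show that
\begin{equation}\label{goal2}
\sum_{p,b}|a_p|\,|\Sigma(\beta_{p,b},Np)|\ \ll\ P\,X^{3/4+\e}\,.
\end{equation}

For each pair $(p,b)$, choose by Dirichlet's theorem a reduced fraction $u/c$ with
\[
1\le c\le C\,,\qquad|c\beta_{p,b}-u|\le1/C\,.
\]
The integer $k=pu-bc$ then satisfies
\begin{equation}\label{approx}
|c\alpha-k|\ =\ p\,|c\beta_{p,b}-u|\ \le\ p/C\ \le\ 2P/C\,.
\end{equation}

Suppose first that $p\mid c$ for some pair. Then $c=pc_0$ and $k=pk_0$, where $k_0=u-bc_0$ is coprime to $c_0$. By (\ref{approx}),
\[
c_0+N|c_0\alpha-k_0|\ \le\ \frac CP+\frac NC\ =\ 2\sqrt{N/P}\,.
\]
Corollary \ref{major} gives $\Sigma(\alpha,N)\ll N^{3/4+\e}P^{-1/4}$, so (\ref{goal}) holds directly.

We may therefore assume that $p\nmid c$ for every pair. Then $(k,c)=1$, and
\begin{equation}\label{congruences}
\bar u\equiv p\bar k\pmod c\,,\qquad b\equiv-k\bar c\pmod p\,.
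\end{equation}
In particular, $p$ and $k/c$ together determine $b$. Thus all the denominators $c$ come from good approximations to the single number $\alpha$. This limits both their number and their common divisors, as we now show.

For $Y=2,4,8,\dots$ with $Y\le P$, let $\mathcal V_Y$ be the set of reduced fractions $k/c$ such that
\[
C/Y<c\le2C/Y\,,\qquad|c\alpha-k|\le2P/C\,.
\]

\begin{lem}\label{spacing}
The set $\mathcal V_Y$ has $O(P/Y)$ elements. Distinct elements $k/c$ and $k'/c'$ have distinct denominators, and $(c,c')\le8P/Y$. For each fixed $k/c\in\mathcal V_Y$, the sum of $(c,c')$ over the other elements $k'/c'$ is $O(X^\e P)$.
\end{lem}

\begin{proof}
The non-zero integer $kc'-k'c$ is divisible by $(c,c')$, and
\begin{equation}\label{det}
|kc'-k'c|\ \le\ c'\,|c\alpha-k|+c\,|c'\alpha-k'|\ \le\ 8P/Y\,.
\end{equation}
This bounds $(c,c')$. It also excludes $c=c'$, since $c>C/P>8P$.

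All of $\mathcal V_Y$ lies in an interval of length $4PY/C^2$. The elements whose denominator is divisible by a given $f$ are at least $fY^2/(4C^2)$ apart, so there are at most $1+16P/(fY)$ of them. The case $f=1$ gives the first assertion. For the last, multiply this count by $f$ and sum over the divisors $f\le8P/Y$ of $c$.
\end{proof}

Let $\mathcal P_Y$ be the set of pairs $(p,b)$ whose fraction $k/c$ lies in $\mathcal V_Y$. The next estimate is the heart of the proof. For bounded $Y$, it bounds the whole sum of squares by what (\ref{miller}) allows for a single term.

\begin{lem}\label{bessel}
We have
\[
\sum_{(p,b)\in\mathcal P_Y}|\Sigma(\beta_{p,b},Np)|^2\ \ll\ X^{3/2+\e}\,Y\,.
\]
\end{lem}

\begin{proof}
For $(p,b)\in\mathcal P_Y$,
\[
1+Np\,|\beta_{p,b}-u/c|\ \le\ 1+2C/c\ \le\ 3Y\,,\qquad3Yc\ \le\ 6\sqrt{Np}\,.
\]
Hence lemma \ref{meansquare} applies, with $Np$ and $3Y$ in place of $X$ and $Y$, and with the same values $M=X^{2\e}C$ and $T=X^{2\e}Y$ for all pairs.

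Fix the sign, the number $t$, and the integer $d$. We may suppose $d\le\sqrt M$, since (\ref{D}) is empty otherwise. By (\ref{congruences}),
\begin{equation}\label{Dsum}
\sum_{\substack{(p,b)\in\mathcal P_Y\\ d\mid c}}|D_d^\pm(u/c,t)|^2\ =\ \frac1d\sum_{\substack{(p,b)\in\mathcal P_Y\\ d\mid c}}\frac1{c/d}\,\Bigl|\sum_m\xi_m\,S(\pm p\bar k,m;c/d)\Bigr|^2,
\end{equation}
where $\xi_m=a_{m,d}\,m^{-1/2-it}$ for $1\le m\le M/d^2$, and $\xi_m=0$ otherwise.

We apply proposition \ref{sieve} to the moduli $c/d$, with
\[
Q=\frac C{Yd}\,,\qquad L=\frac Md\,,\qquad U=P\,.
\]
By lemma \ref{spacing}, the modulus determines $k/c$, and then $p$ determines $b$. Moreover $Q\ge C/(P\sqrt M)>P$. Different primes $p$ therefore give different invertible classes $\pm p\bar k$ modulo $c/d$, and no term in (\ref{Dsum}) is repeated. Again by lemma \ref{spacing},
\[
\frac{(c/d,c'/d)}Q\ =\ \frac{(c,c')\,Y}C\ \le\ \frac{8P}C\,,\qquad\text{so that}\qquad G\ \ll\ X^\e P\,(P/C)^\eta\,.
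\]
Thus $UG\ll X^\e$, by (\ref{balance}), and (\ref{Dsum}) is
\[
\ll\ X^\e M\sum_{m\le M/d^2}\frac{|a_{m,d}|^2}{md^2}\,.
\]
By (\ref{RS}), the sum of this over $d$ is $O(X^\e C)$. Integrating over $|t|\le T$, we conclude from lemma \ref{meansquare} that the sum in question is $O(P^2+X^{1+\e}YC)$.
\end{proof}

Each prime $p$ occurs in at most $|\mathcal V_Y|\ll P/Y$ pairs of $\mathcal P_Y$. Cauchy's inequality, (\ref{PNT}) and lemma \ref{bessel} now give
\[
\sum_{(p,b)\in\mathcal P_Y}|a_p|\,|\Sigma(\beta_{p,b},Np)|\ \ll\ \Bigl(\frac{P^2}Y\Bigr)^{1/2}\bigl(X^{3/2+\e}Y\bigr)^{1/2}\ \ll\ P\,X^{3/4+\e}\,.
\]
There are only $O(\log P)$ values of $Y$.

The pairs which belong to no $\mathcal P_Y$ have $c\le2C/P$. As in (\ref{det}), any two of the corresponding fractions satisfy $|kc'-k'c|\le8$. A vector in $\Z^2$ is determined by its determinants with two independent vectors, so there are only $O(1)$ such fractions. Hence there are only $O(1)$ remaining values of $b$ for each $p$. By (\ref{miller}), these pairs contribute
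\[
\ll\ X^{3/4+\e}\sum_p|a_p|\ \ll\ P\,X^{3/4+\e}\,.
\]
This establishes (\ref{goal2}), and with it (\ref{goal}) and theorem \ref{main}.\hfill$\square$

\section{Final remarks}\label{final}

The value of $\eta$ entered the last section only through (\ref{balance}). Suppose that proposition \ref{short} holds with some exponent $0<\eta\le\frac12$, at least when $(B,s)=1$. The same proof, with $P=N^{\eta/(4+\eta)}$, then gives theorem \ref{main} with
\begin{equation}\label{general}
\theta\ =\ \frac34-\frac\eta{16+4\eta}\,.
\end{equation}
Hooley's Hypothesis R$^*$ \cite{Ho}, which predicts square root cancellation in incomplete Kloosterman sums, would allow $\eta=\frac12$. It therefore implies the exponent $13/18$.

We have not tried to optimize the unconditional saving. Part of the loss comes from prime powers. For squarefree $r$, the exponent $5/6$ in lemma \ref{complete} can be replaced by $1/2$, and the proof of proposition \ref{short}, with $J=r^{1/8}$, gives $\eta=1/32$. We have also made no use of the averages over $p$ in estimating the correlations (\ref{correlation}).

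The cancellation conjecture itself remains open for $GL(3)$, and (\ref{general}) shows that even Hypothesis R$^*$ would leave this argument well short of it. What the argument does show is that $3/4$, the limit of Voronoi summation combined with Weil's estimate, is not the true exponent.

\end{document}
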